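\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Strict commutativity without associativity}
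\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected $H$-space with a strictly commutative multiplication is, after localization at $2$, a product of Eilenberg--Mac Lane spaces. Neither associativity nor finiteness is assumed. More generally, for every prime $p$ and every permutation group $\Gamma$, we determine the connected $p$-local spaces that carry a $\Gamma$-invariant unital multiplication. We then show that, for any simply connected space, $4^m$ iterations of the symmetric square kill exactly the kernel of the $2$-local Hurewicz map in degrees at most $m$, and we prove the analogue at odd primes. We give applications to algebras over operads and to spaces with means.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Moore and of Dold and Thom \cite{dold-thom} says that a connected commutative topological monoid is weakly equivalent to a product of Eilenberg--Mac Lane spaces. We call such a space a GEM. This theorem is the reason that commutativity in homotopy theory is imposed through operads with free symmetric group actions. Its proof uses associativity as much as commutativity, since it needs a retraction of the whole infinite symmetric product $\SP^\infty X$ onto $X$. A commutative multiplication with a unit provides only a retraction of the symmetric square.

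The problem of deciding which spaces have such a multiplication goes back to James \cite{james-symmetric, james-commutative}, who studied commutative products and symmetric functions of several variables on spheres. Away from the order of the symmetry group one can average, as in the work of Adams \cite{adams} on spheres and of Iriye and Kono \cite{iriye-kono} on local $H$-spaces. At the primes dividing that order, the answers known to us need finiteness hypotheses. Building on Browder's work \cite{browder}, Hubbuck \cite{hubbuck} proved that a connected finite homotopy commutative $H$-space is a torus, and Slack, Lin and Williams treated $H$-spaces whose mod $2$ cohomology is a finitely generated algebra \cite{lin-williams}. These results use only homotopy commutativity, which every infinite loop space enjoys, so they cannot extend to all spaces. Aguilar and Prieto \cite{aguilar-prieto} study symmetric operations on general spaces through transfers for ramified coverings, but their characterization requires a compatible family of operations in all arities.

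In this paper, we solve the problem locally at each prime, with no finiteness hypothesis. We prove that if a connected space $X$ has a unital $p$-ary multiplication that is invariant under cyclic permutations, then $X_{(p)}$ is a GEM (Theorem \ref{thm:splitting}). Thus, at the prime $2$, associativity can simply be deleted from the hypotheses of the Moore--Dold--Thom theorem. For any $\Gamma \le \Sigma_n$ with $n\ge 2$, it follows that the connected $p$-local spaces with a $\Gamma$-invariant unital multiplication are the GEMs if $p$ divides $|\Gamma|$, and are the $H$-spaces otherwise (Theorem \ref{thm:classification}).

Our second main result concerns spaces with no multiplication at all. G.~W.~Whitehead conjectured that, $p$-locally and in the stable range, a homotopy class of $\SP^{p^k}X$ that dies in $\SP^\infty X$ already dies in $\SP^{p^{k+1}}X$. For $k=0$ this would say that $\SP^p$ kills the kernel of the Hurewicz map. The conjecture holds for spheres, by work of Kahn and Priddy \cite{kahn-priddy}, Kuhn \cite{kuhn}, and Kuhn and Priddy \cite{kuhn-priddy}, but Welcher showed that it fails for general spaces; see \cite{miller}. We prove that the case $k=0$ holds for every simply connected space, and in all degrees, if the functor is iterated. In degrees at most $m$, it is enough to iterate the $p$-fold cyclic product $4^m$ times, and this also makes every $p$-local homology class spherical (Theorem \ref{thm:hurewicz}).

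Both proofs start from the fact that symmetry groups of operations are closed under wreath products. This is the closure property behind the indexing systems of Blumberg and Hill \cite{blumberg-hill} and the realizable sequences of Guti\'errez and White \cite{gutierrez-white}. From one cyclic operation it produces operations invariant under the Sylow $p$-subgroups of all symmetric groups. One would like to pass to the full symmetric groups by the transfer, as in the work of Kahn and Priddy, but there is no transfer for maps into an arbitrary space. We get around this by applying the transfer only to Eilenberg--Mac Lane spaces, where the question is linear, and then climbing the Postnikov tower.

Section \ref{sec:prelim} fixes notation for simplicial modules and permutation products. Section \ref{sec:linear} contains the transfer argument. We prove the splitting theorem and the local classification in Section \ref{sec:splitting}, where we also show by an example that the classification has no naive integral form. Section \ref{sec:hurewicz} treats iterated products. In Section \ref{sec:applications}, we characterize the operads all of whose connected algebras are $p$-locally GEMs, and we list the $p$-local spaces that admit an $n$-mean. The connectivity estimates used throughout are checked in Appendix \ref{appendix}.

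\section{Preliminaries} \label{sec:prelim}

In this section we collect the facts we need about localization, simplicial modules, and permutation products.

\subsection{Spaces}

A \emph{space} is a pointed simplicial set, or its realization. Maps and homotopies are pointed, and homology is reduced. A map is \emph{$d$-connected} if it is bijective on $\pi_j$ for $j<d$ and surjective on $\pi_d$. We write $P_mX$ for the $m$-th Postnikov section, so that $X\to P_mX$ is $(m+1)$-connected. A \emph{GEM} is a space weakly equivalent to $\prod_{j\ge 1}K(A_j,j)$ for some abelian groups $A_j$.

Throughout, $\sS$ is a nonempty set of primes and $R=\Z_{(\sS)}$ is obtained from $\Z$ by inverting the other primes. A connected nilpotent space is \emph{local} if it is $\sS$-local, or equivalently if it is $\F_\ell$-acyclic for all $\ell\notin\sS$. The localization of $X$ is denoted $X_{(\sS)}$. An $R$-homology isomorphism induces a bijection on homotopy classes of maps into any local space \cite[Chapter V]{bousfield-kan}.

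\subsection{Simplicial modules}

Let $R[X]$ be the free simplicial $R$-module on $X$ modulo the basepoint. Then $\pi_*R[X]=H_*(X;R)$, and the inclusion of generators $h\colon X\to R[X]$ induces the Hurewicz map. Let $\sD$ be the homotopy category of simplicial $R$-modules, which is the connective part of the derived category of $R$. If $M$ is a simplicial $R$-module, a map of spaces $f\colon X\to M$ has a linear extension $\tilde f\colon R[X]\to M$, and this gives an isomorphism $[X,M]\cong \sD(R[X],M)$. The linear extension of $\id_M$ is denoted $\varepsilon_M\colon R[M]\to M$. The Postnikov sections are functors on $\sD$.

Since $R$ is a principal ideal domain, every object of $\sD$ is the sum of the objects $K(\pi_j,j)$ given by its homotopy groups. In particular, any family of homomorphisms between the homotopy groups of two objects is induced by a morphism, and $M\to P_dM$ has a section in $\sD$. Moreover,
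\begin{equation} \label{eq:ext}
\sD(K(A',j),K(A,d))=\Ext_R^{d-j}(A',A)=0 \qquad \text{for } d\ge j+2.
\end{equation}

\begin{lemma} \label{lemma:counit}
For every simplicial $R$-module $M$, the map $\varepsilon_M$ has a section in $\sD$, provided $M$ is connected.
\end{lemma}

\begin{proof}
Choose $s\colon M\to R[M]$ in $\sD$ inducing $h_*$ on homotopy groups. Since $\varepsilon_M h=\id$, the morphism $\varepsilon_M s$ is invertible, and $s(\varepsilon_M s)^{-1}$ is a section.
\end{proof}

\subsection{Permutation products}

Let $\Gamma\le\Sigma_n$ with $n\ge 2$, and put $T_\Gamma X=X^n/\Gamma$. We write $T_p$ when $\Gamma$ is the cyclic group $C_p\le\Sigma_p$, and $\SP^n$ when $\Gamma=\Sigma_n$.

Suppose that $\Gamma$ is transitive, and write $T=T_\Gamma$. The iterate $T^rX$ is the quotient of $X^{n^r}$ by the $r$-fold wreath product $\Gamma\wr\dots\wr\Gamma$. There are natural maps
\begin{align*}
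i&\colon X\to T^rX, & i(x)&=[x,*,\dots,*],\\
\oplus&\colon X\times X\to TX, & x\oplus y&=[x,y,*,\dots,*],\\
t&\colon T^rX\to R[X], & t[x_1,\dots,x_{n^r}]&=h(x_1)+\dots+h(x_{n^r}).
\end{align*}
They satisfy $ti=h$, $x\oplus *=*\oplus x=i(x)$, and $t(y\oplus y')=t(y)+t(y')$ for $y,y'\in T^rX$. The map $t\colon T^{r'+r}X\to R[X]$ is the composite of $t\colon T^{r'}(T^rX)\to R[T^rX]$ with $\tilde t\colon R[T^rX]\to R[X]$. The map $\tilde t$, taken over $\Z$, induces a natural homomorphism
\[
t^*\colon H^d(X;A)\longrightarrow H^d(T^rX;A)
\]
with $i^*t^*=\id$, and likewise for pairs. For a simplicial $R$-module $K$, we write $\alpha=\varepsilon_K t\colon T^rK\to K$ for the sum of the coordinates.

If $p$ divides $|\Gamma|$, choose an element of order $p$ and one of its $p$-cycles. Placing $p$ coordinates along this cycle, and the basepoint elsewhere, defines a natural map $\nu_p\colon T_p\to T_\Gamma$. This does not need transitivity. In the transitive case, the iterates $\nu_p\colon T_p^r\to T^r$ satisfy $t\nu_p=t$.

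The following lemma is proved in Appendix \ref{appendix}.

\begin{lemma} \label{lemma:connectivity}
Let $\Gamma$ be transitive, and let all spaces be connected.
\begin{itemize}
\item[{\rm (i)}] The functor $T$ preserves weak equivalences, $d$-connected maps, and homology isomorphisms with coefficients in $\F_\ell$ or in a subring of $\Q$.
\item[{\rm (ii)}] If $E\to K$ is $m$-connected, where $m\ge 0$, then $i_*\colon H_j(K,E)\to H_j(T^rK,T^rE)$ is an isomorphism for $j\le m+1$.
\item[{\rm (iii)}] If $X$ is $(c-1)$-connected, where $c\ge 2$, then the pair $(T^rX,X)$ is $(c+1)$-connected.
\end{itemize}
\end{lemma}

By (i), if $X$ is simply connected then so is $T^rX$, and $T^r(X_{(\sS)})$ is its localization.

\begin{definition}
A \emph{$\Gamma$-product} on $X$ is a map $\mu\colon T_\Gamma X\to X$ in the homotopy category whose restriction to each of the $n$ coordinate axes is the identity.
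\end{definition}

The images of the axes form a subcomplex of $T_\Gamma X$, namely a wedge of copies of $X$ indexed by the orbits of $\Gamma$. By homotopy extension, a CW complex has a $\Gamma$-product if and only if it has a strictly $\Gamma$-invariant operation $X^n\to X$ with a strict unit. So a $\Sigma_2$-product amounts to a strictly commutative $H$-structure. Such an operation on an arbitrary topological space induces a $\Gamma$-product on its singular complex. A space with a $\Gamma$-product is an $H$-space, and it has a $C_p$-product $\mu\nu_p$ for each $p$ dividing $|\Gamma|$.

\section{Cyclic products of simplicial modules} \label{sec:linear}

In this section $K$ is a connected simplicial $R$-module, and $\iota\colon I\to R[K]$ is the kernel of $\varepsilon_K$. We show that, in a range of degrees, $\iota$ factors in $\sD$ through a sum of the maps
\[
\delta_p=\tilde t-R[\alpha]\colon R[T_p^uK]\longrightarrow R[K].
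\]
The map $\delta_p$ compares the formal sum of the coordinates with their actual sum in $K$.

\begin{proposition} \label{prop:linear}
Let $d\ge 1$ and $2^u>d$. There are morphisms $\lambda_p\colon I\to R[T_p^uK]$ in $\sD$, indexed by a finite subset of $\sS$, such that $P_d\bigl(\sum_p\delta_p\lambda_p\bigr)=P_d(\iota)$.
\end{proposition}

\begin{proof}
Consider $\Delta=\varepsilon_{R[K]}-R[\varepsilon_K]\colon R[R[K]]\to R[K]$. The module $I$ is connected, because $\varepsilon_K$ is surjective on $\pi_1$. Let $s$ be a section of $\varepsilon_I$, as in Lemma \ref{lemma:counit}. Since $\varepsilon_K\iota=0$, we have
\[
\Delta\circ R[\iota]\circ s=\iota\,\varepsilon_I s=\iota.
\]
So $\iota$ factors through $\Delta$.

Next we replace $R[K]$ by a finite symmetric product. Put $N=d+1$ and $e=R[t]\colon R[\SP^NK]\to R[R[K]]$. The map $\SP^\infty K\to\Z[K]$ is a weak equivalence by the Dold--Thom theorem \cite{dold-thom, spanier}, and $\Z[K]\to R[K]$ is a weak equivalence because $K$ is local. The quotient $R[\SP^kK]/R[\SP^{k-1}K]$ is $\Sym^k(R[K])$, and the $k$-th symmetric power of a connected, degreewise free simplicial module has no homotopy below degree $k$ \cite[Satz 12.1]{dold-puppe}. Hence $P_d(e)$ is invertible. As $R[\SP^NK]\to P_dR[\SP^NK]$ has a section, there is a morphism $e'\colon R[R[K]]\to R[\SP^NK]$ with $P_d(ee')=\id$. Setting $\lambda=e'R[\iota]s$, we obtain
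\[
P_d(\Delta e\lambda)=P_d(\iota).
\]
Note that $\Delta e$ sends the generator $[x_1,\dots,x_N]$ to $\sum_a h(x_a)-h(\sum_a x_a)$.

For $p\in\sS$, let $W_p$ be a Sylow $p$-subgroup of $\Sigma_N$, and let $q_p\colon K^N/W_p\to\SP^NK$ be the projection. The transfer $\tau_p\colon R[\SP^NK]\to R[K^N/W_p]$ sends the orbit of $x$ to the sum of the orbits $W_pgx$, taken over the cosets $W_pg$. Thus $R[q_p]\tau_p$ is multiplication by $[\Sigma_N:W_p]$. No maximal ideal of $R$ contains all of these indices, so there is a finite sum $\sum_p a_p[\Sigma_N:W_p]=1$ with $a_p\in R$.

Finally, $N\le p^u$, and the $u$-fold wreath product of $C_p$ is a Sylow $p$-subgroup of $\Sigma_{p^u}$. It therefore contains a conjugate of $W_p$. Padding an $N$-tuple with zeros and applying the conjugating permutation defines a map $w_p\colon K^N/W_p\to T_p^uK$, and $\delta_pR[w_p]=\Delta eR[q_p]$. With $\lambda_p=a_pR[w_p]\tau_p\lambda$, we get $\sum_p\delta_p\lambda_p=\Delta e\lambda$.
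\end{proof}

\begin{definition}
Let $\mu$ be a $C_p$-product on $Y$. A class $x\in H^d(Y;A)$ is \emph{additive for $\mu$} if $\mu^*x=t^*x$ in $H^d(T_pY;A)$.
\end{definition}

An additive class is primitive for the multiplication $\mu\circ\oplus$. The next corollary shows that additivity is a much stronger condition.

\begin{corollary} \label{cor:additive-EM}
Let $A$ and $A'$ be $R$-modules, let $j\ge 1$, and let $d\ge j+2$. If a class $x\in H^d(K(A',j);A)$ is additive for the $C_p$-product $\alpha$ for every $p\in\sS$, then $x=0$.
\end{corollary}

\begin{proof}
Put $K=K(A',j)$, and write $\alpha_u$ for the sum map on $T_p^uK$. Then $\alpha_{u+1}=\alpha_1\circ T_p(\alpha_u)$, so naturality of $t^*$ gives
\[
\alpha_{u+1}^*x=T_p(\alpha_u)^*t^*x=t^*\alpha_u^*x.
\]
By induction, $\alpha_u^*x=t^*x$ on $T_p^uK$ for all $u$. This says that $\tilde x\delta_p=0$ in $\sD$. Since $\tilde x\colon R[K]\to K(A,d)$ factors through $P_dR[K]$, Proposition \ref{prop:linear} gives $\tilde x\iota=0$. Hence $\tilde x$ factors in $\sD$ through $\varepsilon_K\colon R[K]\to K$, and it vanishes by \eqref{eq:ext}.
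\end{proof}

\section{Proving that spaces with cyclic products split} \label{sec:splitting}

In this section we prove our first main theorem, and we deduce the local classification of spaces with a $\Gamma$-product.

\begin{theorem} \label{thm:splitting}
Let $X$ be a connected space that has a $C_p$-product for every $p\in\sS$. Then $X_{(\sS)}$ is a GEM. In particular, the $2$-localization of a connected, strictly commutative $H$-space is a GEM.
\end{theorem}

No compatibility between the products at different primes is required. Taking $\sS$ to be the set of all primes, we see that a connected space is a GEM if and only if it is a retract of $T_pX$, along $i$, for every prime $p$.

The proof needs two lemmas about the Postnikov tower. Suppose that $X$ is connected and has a $C_p$-product. Being an $H$-space, $X$ is simple. By Lemma \ref{lemma:connectivity}(i), the map $T_pX\to T_pP_jX$ is $(j+1)$-connected, so the composite $T_pX\to X\to P_jX$ extends uniquely up to homotopy over $T_pP_jX$. This gives each $P_jX$ a $C_p$-product, still denoted $\mu$, and the projections $q\colon P_jX\to P_{j-1}X$ satisfy $q\mu\simeq\mu T_p(q)$.

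\begin{lemma} \label{lemma:k-additive}
Let $X$ be a connected space with a $C_p$-product $\mu$. For $m\ge 2$, the Postnikov invariant $k\in H^{m+1}(P_{m-1}X;\pi_mX)$ is additive for $\mu$.
\end{lemma}

\begin{proof}
Write $Y=P_mX$, $Y'=P_{m-1}X$, $A=\pi_mX$, and $y=\mu^*k-t^*k$. Since $q^*k=0$, we have $T_p(q)^*y=0$, so $y$ comes from $H^{m+1}(T_pY',T_pY;A)$. The map $q$ is $m$-connected. By Lemma \ref{lemma:connectivity}(ii) and the universal coefficient theorem, $i^*$ identifies this group with $H^{m+1}(Y',Y;A)$, and the inverse must be $t^*$. Hence $y=t^*y'$ for some $y'\in H^{m+1}(Y';A)$. But $y'=i^*y=k-k=0$.
\end{proof}

\begin{lemma} \label{lemma:devissage}
Let $X$ be a local space with a chosen $C_p$-product for each $p\in\sS$. Suppose that $P_lX\to P_{l-1}X$ has a homotopy section for $1\le l\le j$. Let $A$ be an $R$-module and let $d\ge j+2$. If $x\in H^d(P_jX;A)$ is additive for all the chosen products, then $x=0$.
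\end{lemma}

\begin{proof}
We induct on $j$, the case $j=0$ being trivial. Write $Y=P_jX$ and $Y'=P_{j-1}X$. Let $f\colon K\to Y$ be the fiber of $q\colon Y\to Y'$, where $K$ is a simplicial $R$-module of type $K(\pi_jX,j)$.

Fix $p\in\sS$, with chosen product $\mu$. The space $T_pK$ is $(j-1)$-connected, so $\mu T_p(f)\simeq f\rho$ for some $\rho\colon T_pK\to K$. The map $\rho i$ induces the identity on $\pi_j$, so $\rho i\simeq\id=\alpha i$. Lemma \ref{lemma:connectivity}(ii), applied to $*\to K$, shows that $i^*$ is bijective on $H^j(-;\pi_jX)$. Hence $\rho\simeq\alpha$, and $f^*x$ is additive for $\alpha$. This holds for every $p\in\sS$, so $f^*x=0$ by Corollary \ref{cor:additive-EM}.

Let $s$ be a homotopy section of $q$. Using any one of the products, define $g\colon K\times Y'\to Y$ by $g(a,b)=\mu(f(a)\oplus s(b))$. This map induces $f_*+s_*$ on homotopy groups, so it is a weak equivalence. Moreover $qg\simeq\pr_2$. Since $x$ is primitive,
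\[
g^*x=\pr_1^*f^*x+\pr_2^*s^*x=g^*q^*s^*x.
\]
Therefore $x=q^*x'$, where $x'=s^*x$. For every $p\in\sS$ we now have
\[
T_p(q)^*(\mu^*x'-t^*x')=\mu^*x-t^*x=0.
\]
The map $T_p(q)$ has the homotopy section $T_p(s)$, so $x'$ is additive. By induction, $x'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splitting}]
By Lemma \ref{lemma:connectivity}(i), the map $T_pX\to T_p(X_{(\sS)})$ is an $R$-homology isomorphism. So each product extends to $X_{(\sS)}$, and we may assume that $X$ is local. Let $m\ge 2$, and suppose that $P_lX\to P_{l-1}X$ has a homotopy section for $l<m$, as is clear when $m=2$. The Postnikov invariant in $H^{m+1}(P_{m-1}X;\pi_mX)$ is additive by Lemma \ref{lemma:k-additive}, hence zero by Lemma \ref{lemma:devissage}. Thus $P_mX\simeq P_{m-1}X\times K(\pi_mX,m)$ over $P_{m-1}X$, and the induction continues. For each $m\ge 1$ we obtain a map $X\to K(\pi_mX,m)$ that is an isomorphism on $\pi_m$. Together these maps form a weak equivalence.
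\end{proof}

We can now give the classification. Part (ii) is the averaging phenomenon of \cite{adams, iriye-kono}; we claim no novelty for it, and include a proof for completeness.

\begin{theorem} \label{thm:classification}
Let $\Gamma\le\Sigma_n$ with $n\ge 2$, and let $X$ be a connected nilpotent $p$-local space.
\begin{itemize}
\item[{\rm (i)}] If $p$ divides $|\Gamma|$, then $X$ has a $\Gamma$-product if and only if it is a GEM.
\item[{\rm (ii)}] If $p$ does not divide $|\Gamma|$, then $X$ has a $\Gamma$-product if and only if it is an $H$-space.
\end{itemize}
\end{theorem}

\begin{proof}
A GEM is equivalent to a simplicial abelian group, where the sum of the coordinates is a $\Gamma$-product. So (i) follows from Theorem \ref{thm:splitting} with $\sS=\{p\}$.

For (ii), let $X$ be an $H$-space. We may assume that $\Gamma$ is transitive, since products defined on the separate orbits can be multiplied together. The suspension $\Sigma(X^n)$ is simply connected and $p$-local. Adding the maps $\Sigma\gamma$ for $\gamma\in\Gamma$, and composing with a homotopy inverse of $|\Gamma|\cdot\id$, gives a self-map $e$ that induces the averaging idempotent on homology. The pinch map $\Sigma(X^n)\to\Tel(e)\vee\Tel(1-e)$ to the wedge of mapping telescopes is a homology isomorphism, hence an equivalence. By the transfer, the summand $\Tel(e)$ maps by an equivalence to $\Sigma T_\Gamma X$. We obtain a homotopy section $\zeta\colon\Sigma T_\Gamma X\to\Sigma(X^n)$ of the projection whose image in homology consists of the invariant classes.

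The composite $(\Sigma\pr_1+\dots+\Sigma\pr_n)\circ\zeta\circ\Sigma i$ induces the identity on $H_*(\Sigma X)$. So $\Sigma i$ has a left homotopy inverse, whose adjoint $T_\Gamma X\to\Omega\Sigma X$ extends the canonical map $X\to\Omega\Sigma X$. For a connected $H$-space the latter map has a left homotopy inverse \cite{james-reduced}, and composing with it gives a $\Gamma$-product.
\end{proof}

One might expect an $H$-space to have a strictly commutative multiplication as soon as its $2$-localization is a GEM. This is false, even for infinite loop spaces.

\begin{example} \label{ex:integral}
Let $K=K(\Z[1/3],2)$, let $z\in H^2(K;\F_2)$ be the nonzero class, and let $k=\beta\,\mathrm{Sq}^2z\in H^5(K;\Z)$, where $\beta$ is the integral Bockstein. Since $z^2\ne0$ and $H^4(K;\Z)=0$, we have $k\ne 0$. The fiber $X$ of $k$ is an infinite loop space. The class $z^2$ lifts to $H^4(K;\Z_{(2)})$, so $X_{(2)}$ is a GEM.

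Suppose that $X$ had a $\Sigma_2$-product. By Lemma \ref{lemma:connectivity}(ii), the only $\Sigma_2$-product on $P_3X=K$ is $\alpha$, so Lemma \ref{lemma:k-additive} would give $\alpha^*k=t^*k$. Restrict this equation along $T_2(S^2[1/3])\to T_2K$. The right side becomes zero, because $H^5(S^2[1/3];\Z)=0$. The left side becomes the restriction of $k$ along $\mathbb{C}P^2[1/3]\to\mathbb{C}P^\infty[1/3]$, because $T_2S^2=\mathbb{C}P^2$. This restriction is an isomorphism on $H^5(-;\Z)=\Ext(H_4(-),\Z)$, which is a contradiction.
\end{example}

\section{Iterated products and the Hurewicz map} \label{sec:hurewicz}

In this section $\Gamma\le\Sigma_n$ is transitive, $T=T_\Gamma$, and $\sS$ is the set of primes dividing $|\Gamma|$. The main case is $T=T_p$ and $R=\Z_{(p)}$. We prove that, through a range of degrees, the iterates of $T$ contain the localized infinite symmetric product $R[X]$ as a retract under $X$.

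\begin{theorem} \label{thm:hurewicz}
Let $X$ be simply connected, let $m\ge 2$, and let $r\ge 4^m$. There is a map
\[
\sigma\colon R[X]\longrightarrow P_m(T^rX)_{(\sS)}
\]
such that $\sigma h$ is homotopic to the map induced by $i$, and $P_m(t)\sigma$ is homotopic to the projection $R[X]\to P_mR[X]$. Consequently, for $j\le m$:
\begin{itemize}
\item[{\rm (i)}] the kernel of $i_*\colon\pi_j(X)\otimes R\to\pi_j(T^rX)\otimes R$ equals the kernel of the Hurewicz map $\pi_j(X)\otimes R\to H_j(X;R)$;
\item[{\rm (ii)}] the map $t_*\colon\pi_j(T^rX)\otimes R\to H_j(X;R)$ is a split surjection.
\end{itemize}
\end{theorem}

The proof is an induction on the difference between $m$ and the connectivity of $X$, and it uses three lemmas. Let $\sH_m$ be the homotopy category of connected spaces with the maps $X\to P_mX$ inverted, so that $\sH_m(X,Y)=[X,P_mY]$. The functors $T$, $R[-]$, and finite products preserve $(m+1)$-connected maps. Hence they descend to $\sH_m$, as do the natural maps $h$, $i$, $\oplus$, $t$, and $\tilde t$.

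\begin{definition}
A simply connected local space $X$ is \emph{$(m,r)$-good} if there is a morphism $\sigma\colon R[X]\to T^rX$ in $\sH_m$ with $\sigma h=i$ and $t\sigma=\id$.
\end{definition}

An $(m,r)$-good space is $(m',r')$-good whenever $m'\le m$ and $r'\ge r$.

\begin{lemma} \label{lemma:factor}
Let $X$ be simply connected and local. If $i\colon X\to T^rX$ factors in $\sH_m$ through an $(m,r')$-good space, then $X$ is $(m,r+r')$-good.
\end{lemma}

\begin{proof}
Write $i=ba$, with $a\colon X\to Y$ and $b\colon Y\to T^rX$, and let $\sigma_Y\colon R[Y]\to T^{r'}Y$ exhibit $Y$ as good. Put $\sigma=T^{r'}(b)\,\sigma_Y R[a]$. By naturality,
\[
\sigma h=T^{r'}(b)\,ia=iba=i,\qquad
t\sigma=\tilde t\,R[b]\,t\sigma_YR[a]=\tilde t\,R[i]=\id. \qedhere
\]
\end{proof}

The next lemma reduces the case of a simplicial module to that of a more highly connected space.

\begin{lemma} \label{lemma:modules-good}
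Let $c\ge 2$ and $2^u>d$. If every $(c+1)$-connected local space is $(d,r)$-good, then every $(c-1)$-connected simplicial $R$-module $K$ is $(d,r+u+2)$-good.
\end{lemma}

\begin{proof}
Let $f\colon F\to T^{u+1}K$ be the homotopy fiber of $\alpha\colon T^{u+1}K\to K$. Since $\alpha i=\id$, we have $\pi_*F\cong\pi_*(T^{u+1}K,K)$. By Lemma \ref{lemma:connectivity}, $F$ is local and $(c+1)$-connected. Let $\sigma_F\colon R[F]\to T^rF$ exhibit it as $(d,r)$-good.

Define $a,b\colon T^uK\to T^{u+1}K$ by
\[
a(y)=y\oplus i(-\alpha y),\qquad b(y)=i(\alpha y)\oplus i(-\alpha y),
\]
where $i\colon K\to T^uK$. Then $\alpha a=\alpha b=0$, so these maps have lifts $a',b'\colon T^uK\to F$. Since $ta-tb=t-h\alpha$, we have
\[
\tilde t\,R[f]\,(R[a']-R[b'])\,R[\nu_p]=\delta_p \qquad\text{for all } p\in\sS.
\]
Take $\lambda_p$ as in Proposition \ref{prop:linear}, and put $\lambda=\sum_p(R[a']-R[b'])R[\nu_p]\lambda_p\colon I\to R[F]$. Then $\tilde t\,R[f]\lambda=\iota$ in $\sH_d$. Hence the morphism
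\[
\theta=T^r(f)\,\sigma_F\lambda\colon I\longrightarrow T^{r+u+1}K
\]
satisfies $t\theta=\tilde t\,R[f]\,t\sigma_F\lambda=\iota$ in $\sH_d$.

The map $K\times I\to R[K]$ given by $(x,z)\mapsto h(x)+z$ is an isomorphism of spaces, under which $h$ corresponds to the inclusion of $K\times 0$. Using this identification, let $\sigma$ be the composite
\[
K\times I\xrightarrow{\ i\times\theta\ }T^{r+u+1}K\times T^{r+u+1}K\xrightarrow{\ \oplus\ }T^{r+u+2}K.
\]
Then $\sigma h=i$ and $t\sigma=h\,\pr_1+\iota\,\pr_2=\id$.
\end{proof}

The last lemma adds one Postnikov stage.

\begin{lemma} \label{lemma:two-stage}
Let $2\le c\le m$, and suppose that every $(c-1)$-connected simplicial $R$-module is $(m+1,r)$-good. Let $K$ be such a module, let $A$ be an $R$-module, and let $q\colon E\to K$ be the homotopy fiber of a map of spaces $k\colon K\to K(A,m+1)$. Then $E$ is $(m,2r)$-good.
\end{lemma}

\begin{proof}
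Let $B$ be a simplicial $R$-module of type $K(A,m+1)$, and let $B'\to B$ be its path fibration, which is a map of simplicial $R$-modules. Then $E=K\times_BB'$. Let $Z=T^rK\times_BB'$ be the homotopy fiber of $\tilde kt\colon T^rK\to B$. If $w\colon E\to B'$ is the projection, then
\[
g=(T^r(q),\tilde wt)\colon T^rE\longrightarrow Z
\]
is a map over $T^rK$, and $gi\colon E\to Z$ is the map of homotopy fibers induced by $i\colon K\to T^rK$. So the composite
\[
\pi_{m+1}(K,E)\longrightarrow\pi_{m+1}(T^rK,T^rE)\longrightarrow\pi_{m+1}(T^rK,Z)
\]
is an isomorphism, both ends being identified with $\pi_{m+1}B$. All three pairs are $m$-connected pairs of simply connected spaces. The first map is an isomorphism by Lemma \ref{lemma:connectivity}(ii) and the relative Hurewicz theorem, and hence so is the second. By the five lemma, $g$ is invertible in $\sH_m$.

Put $Q=P_{m+1}T^rK$. The map $\tilde kt$ extends to $\kappa\colon Q\to B$. Let $Z'$ be the homotopy fiber of $\kappa$; the induced map $Z\to Z'$ is also invertible in $\sH_m$. Since $K$ is $(m+1,r)$-good, there is a map $\sigma\colon R[K]\to Q$ with $\sigma h\simeq i$ and $\kappa\sigma\simeq\tilde k$. Let $L$ be the homotopy fiber of $\tilde k\colon R[K]\to B$. Then $h$ and $\sigma$ induce maps $E\to L\to Z'$.

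This composite and the map $E\to Z'$ given by $gi$ become homotopic in $Q$. They therefore differ by the action of an element of $[E,\Omega B]$, so the second map factors up to homotopy as
\[
E\longrightarrow L\times\Omega B\longrightarrow Z'\times\Omega B\longrightarrow Z'.
\]
Thus $i\colon E\to T^rE$ factors in $\sH_m$ through $L\times\Omega B$. This is a simplicial $R$-module, and it is $(c-1)$-connected because $m\ge c$. It is $(m,r)$-good by hypothesis, so Lemma \ref{lemma:factor} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hurewicz}]
Fix $M\ge 2$, and put $r_e=(M+2)(3^{e+1}-1)$ for $e\ge-1$. We prove the following statement by induction on $e$.
\begin{quote}
If $c\ge 2$, $1\le m\le c+e$, and $m+e\le 2M-2$, then every $(c-1)$-connected local space $X$ is $(m,r_e)$-good.
\end{quote}
If $m<c$, then $X$ and $R[X]$ are trivial in $\sH_m$ and there is nothing to prove. This covers $e=-1$, so assume that $e\ge0$ and $m\ge c$.

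By induction, every $(c+1)$-connected local space is $(m+1,r_{e-1})$-good. Since $m+1\le 2M-1<2^M$, Lemma \ref{lemma:modules-good} applies with $u=M$. It shows that every $(c-1)$-connected simplicial $R$-module is $(m+1,r')$-good, where $r'=r_{e-1}+M+2$.

Also by induction, $X$ is $(m-1,r_{e-1})$-good. So, with $Y=T^{r_{e-1}}X$, there is a map $\sigma\colon R[X]\to P_{m-1}Y$ such that $\sigma h\simeq i$. Let $E$ be the homotopy pullback of $P_mY\to P_{m-1}Y$ along $\sigma$. Then $X\to P_mY$ factors up to homotopy through $E$. As $Y$ is simply connected and local, $E$ is the homotopy fiber of a map $R[X]\to K(\pi_mY,m+1)$, and $\pi_mY$ is an $R$-module. Hence $E$ is $(m,2r')$-good by Lemma \ref{lemma:two-stage}, and $X$ is $(m,r_{e-1}+2r')$-good by Lemma \ref{lemma:factor}. Since $r_{e-1}+2r'=r_e$, the induction is complete.

Now take $c=2$, $m=M$, and $e=M-2$. We have
\[
r_{M-2}<(M+3)3^{M-1}\le(3+1)^M=4^M.
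\]
So every simply connected local space is $(M,r)$-good for $r\ge4^M$. Applying this to $X_{(\sS)}$ gives the map $\sigma$ of the theorem. Part (i) follows from $\sigma h\simeq i$ and $ti=h$, and part (ii) follows from $t\sigma=\id$ in $\sH_m$.
\end{proof}

As a consequence, a symmetric operation constrains a space even if it has no unit.

\begin{corollary} \label{cor:nilpotence}
Let $X$ be simply connected, let $f\colon X^p\to X$ be invariant under cyclic permutations, and put $\varphi(x)=f(x,*,\dots,*)$. Then the $4^m$-th iterate of $\varphi_*$ annihilates the kernel of the Hurewicz map $\pi_m(X)_{(p)}\to H_m(X;\Z_{(p)})$.
\end{corollary}

\begin{proof}
Define $f_r\colon T_p^rX\to X$ by $f_1=f$ and $f_{r+1}=f\circ T_p(f_r)$. Then $f_ri=\varphi^r$, so the claim follows from Theorem \ref{thm:hurewicz}(i).
\end{proof}

\begin{remark}
The set $\sS$ in Theorem \ref{thm:hurewicz} cannot be enlarged. If $p$ does not divide $|\Gamma|$, then $S^3_{(p)}$ is a retract of every $T^rS^3_{(p)}$ by Theorem \ref{thm:classification}(ii), so none of its homotopy dies. Nor can $r$ be chosen independently of $m$. For $X=S^2$, the space $R[X]$ has homology in every positive even degree, while $T^rX$ has dimension $2n^r$, so $\sigma$ can exist only if $n^r\ge\lfloor m/2\rfloor$. We do not know where the optimal $r$ lies between this logarithmic bound and $4^m$.
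\end{remark}

\section{Operads and means} \label{sec:applications}

In this section we give two applications of Theorem \ref{thm:splitting}. The first determines the operads for which the Moore--Dold--Thom theorem holds at a given prime.

Let $\sO$ be an operad in unpointed simplicial sets with $\sO(0)=*$. For $f\in\sO(n)$ and $J\subset\{1,\dots,n\}$, let $f|_J\in\sO(|J|)$ be obtained by inserting the constant into the inputs outside $J$. Let $J(f)$ be the set of indices $a$ such that $f|_{\{a\}}$ lies in the component of the identity of $\sO(1)$. We call $f$ \emph{unital} if $J(f)=\{1,\dots,n\}$. The unital operations form a union of components $\sU(n)\subset\sO(n)$, and they are closed under permutation and restriction.

\begin{theorem} \label{thm:operads}
For a prime $p$, the following are equivalent:
\begin{enumerate}
\item the group $C_p$ fixes a vertex of $\sU(p)$;
\item for some $n$, an element of order $p$ in $\Sigma_n$ fixes a vertex of $\sU(n)$;
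\item every connected $\sO$-algebra is a simple space whose $p$-localization is a GEM;
\item the $p$-localization of the free $\sO$-algebra on $S^{2p}$ is a GEM.
\end{enumerate}
\end{theorem}

\begin{proof}
Restricting a fixed operation to one $p$-cycle shows that (2) implies (1). A vertex as in (1) defines a $C_p$-product on every algebra, so (1) implies (3) by Theorem \ref{thm:splitting}. Clearly (3) implies (4). We assume that (2) fails, and show that (4) fails.

Put $d=2p$ and $X=\Delta^d/\partial\Delta^d$. The free algebra $\sO X$ is the quotient of $\coprod_n\sO(n)\times_{\Sigma_n}X^n$ by the relations $[f;x]=[f|_J;x|_J]$, imposed whenever $x_a=*$ for all $a\notin J$ \cite[Section 2]{may}. Define $\sU X$ in the same way. Both spaces are trivial in simplicial degrees below $d$. The rule $[f;x]\mapsto[f|_{J(f)};x|_{J(f)}]$ respects the relations, and it defines a map $\sO X\to\sU X$ under $X$.

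Filter $\sU X$ by arity. The first stage is $\sU(1)_+\wedge X$, which has $X$ as a retract. The $n$-th quotient is the orbit space of $Y_n=\sU(n)_+\wedge X^{\wedge n}$ under $\Sigma_n$. Since (2) fails, the simplices of $Y_n$ other than the basepoint have stabilizers of order prime to $p$. So the reduced $p$-local chains of $Y_n$ form a nonnegatively graded complex of projective $\Z_{(p)}[\Sigma_n]$-modules. This complex has no homology below degree $nd$, and hence neither do its coinvariants. It follows that $\pi_j(X)_{(p)}\to\pi_j(\sU X)_{(p)}$ is injective for $j\le 2d-2$.

The group $\pi_{2d-3}(S^d)=\pi_{d+2p-3}(S^d)$ contains an element of order $p$ \cite{serre}. Its image in $\pi_{2d-3}(\sO X)_{(p)}$ is therefore nonzero, and has zero Hurewicz image. The Hurewicz map of a GEM is injective, so (4) fails.
\end{proof}

\begin{example}
The operad of commutative unital magmas has a binary operation fixed by $C_2$, and its stabilizers are automorphism groups of binary trees, which are $2$-groups. So the free commutative unital magma on any connected space is a GEM at the prime $2$, and the corresponding statement fails at every odd prime.

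At the other extreme, suppose that each $\sO(n)$ is a universal space for a family $\mathcal{F}_n$ of subgroups of $\Sigma_n$, in the manner of \cite{gutierrez-white}. All the spaces $\sO(n)$ are then contractible. Nevertheless, the connected algebras are all GEMs at $p$ as soon as some $\mathcal{F}_n$ contains a subgroup of order $p$, and only then.
\end{example}

We turn now to means. An \emph{$n$-mean} on $X$ is a symmetric map $f\colon X^n\to X$ with $f(x,\dots,x)=x$. Aumann \cite{aumann} and Eckmann \cite{eckmann} asked which spaces have one, and the question reappeared in the theory of social choice. Weinberger \cite{weinberger} proved that a connected finite complex with an $n$-mean, $n\ge2$, is contractible, and he characterized the complexes that have means of every arity. The following corollary treats a single arity. The restriction on the homotopy groups is due to Eckmann.

\begin{corollary} \label{cor:means}
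Let $n\ge2$, and let $\sS$ be the set of primes that are at most $n$. If a connected CW complex $X$ has an $n$-mean, then $X$ is an $H$-space, its homotopy groups are $\Z[1/n]$-modules, and $X_{(\sS)}$ is a GEM. A connected nilpotent $p$-local complex has an $n$-mean if and only if it is
\begin{itemize}
\item[{\rm (i)}] a rational GEM, when $p$ divides $n$;
\item[{\rm (ii)}] a GEM, when $p<n$ and $p$ does not divide $n$;
\item[{\rm (iii)}] an $H$-space, when $p>n$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $f$ be an $n$-mean and let $\varphi$ be its restriction to an axis. The restrictions of $f_*\colon\pi_j(X)^n\to\pi_j(X)$ to the factors all equal $\varphi_*$, and their images commute. So $\varphi_*$ has abelian image, and $a=\varphi_*(a)^n=\varphi_*(a^n)$ for all $a\in\pi_j(X)$. Hence $\varphi_*$ is bijective and $\pi_j(X)$ is a $\Z[1/n]$-module. Composing $f$ with a homotopy inverse of $\varphi$ gives a $\Sigma_n$-product. The first statement now follows from Theorem \ref{thm:splitting}, and it implies that the conditions listed are necessary.

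Conversely, in each of the three cases $X$ has a $\Sigma_n$-product $\mu$ by Theorem \ref{thm:classification}. The restriction of $\mu$ to the diagonal $X\subset\SP^nX$ multiplies homotopy groups by $n$, so it is a homotopy equivalence. Compose $\mu$ with a homotopy inverse of this restriction. Since the inclusion of the diagonal is a cofibration, the result is homotopic to an $n$-mean.
\end{proof}

\appendix

\section{} \label{appendix}

Here we prove the estimates of Lemma \ref{lemma:connectivity}. The arguments are standard, and the homological part of (i) is due to Dold \cite{dold}. Realization commutes with finite products and with orbits, so we may use either simplicial sets or compactly generated CW complexes.

\begin{proof}[Proof of Lemma \ref{lemma:connectivity}]
Let $f\colon E\to K$ be $d$-connected. For $H\le\Gamma$, the map induced by $f^n$ on $H$-fixed points is a power of $f$, hence is $d$-connected. By equivariant CW approximation, $K^n$ is $\Gamma$-homotopy equivalent under $E^n$ to a complex obtained from $E^n$ by attaching cells $\Gamma/H\times D^j$ with $j>d$. Passing to orbits shows that $T(f)$ is $d$-connected. It follows that $T$ preserves weak equivalences.

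Let $\Lambda$ be $\F_\ell$ or a subring of $\Q$, and let $\Lambda X$ be the unreduced free simplicial module on $X$. A $\Lambda$-homology isomorphism induces a simplicial homotopy equivalence of these modules. The module $\Lambda TX$ is obtained by applying the functor $M\mapsto(M^{\otimes n})_\Gamma$ to $\Lambda X$ in each degree, and any functor applied degreewise preserves simplicial homotopies. This completes the proof of (i).

For the other two parts, let $K$ be a CW complex whose only vertex is the basepoint. Filter $TK$ by the images of the skeleta of the product cell structure on $K^n$. The filtration quotients are wedges of spaces $S^V/H$, with one summand for each orbit of product cells. Here $H$ is the stabilizer of a cell $e_1\times\dots\times e_n$, and it acts on $V=\bigoplus_a\mathbb{R}^{d_a}$, where $d_a=\dim e_a$, by permuting the summands. Write $V=V^H\oplus V'$, and note that $\dim V^H\ge\max_ad_a$. The space $S^V/H$ is the $(\dim V^H)$-fold suspension of $S^{V'}/H$, and $S^{V'}/H$ is the unreduced suspension of $S(V')/H$. The last space is nonempty if $\dim V'\ge1$, and is connected if $\dim V'\ge2$. Therefore
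\begin{equation} \label{eq:cells}
H_j(S^V/H)=0\qquad\text{for } j<\min\Bigl(\sum_ad_a,\ 2+\max_ad_a\Bigr).
\end{equation}

By (i) and iteration, it suffices to prove (ii) and (iii) for $r=1$. For (ii), we may assume that $E$ has a single vertex and that $K$ is obtained from $E$ by attaching cells of dimension at least $m+1$. A product cell that does not map into $TE\cup i(K)$ has at least two factors of positive dimension, and one of its factors has dimension at least $m+1$. So \eqref{eq:cells} gives $H_j(TK,TE\cup i(K))=0$ for $j\le m+1$. Since $TE\cap i(K)=i(E)$, excision shows that $i_*\colon H_j(K,E)\to H_j(TK,TE)$ is surjective in this range. It is injective in all degrees, because $\tilde t$ induces a left inverse.

For (iii), we may assume that all cells of $X$ other than the basepoint have dimension at least $c$. A product cell that does not map into $i(X)$ has two factors of dimension at least $c$. As $2c\ge c+2$, the estimate \eqref{eq:cells} gives $H_j(TX,X)=0$ for $j\le c+1$. Both spaces are simply connected, so the relative Hurewicz theorem finishes the proof.
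\end{proof}

\begin{thebibliography}{BK72}

\bibitem[Ada61]{adams}
J.~F. Adams.
\newblock The sphere, considered as an $H$-space mod $p$.
\newblock {\em Quart. J. Math. Oxford (2)}, 12:52--60, 1961.

\bibitem[AP06]{aguilar-prieto}
M.~A. Aguilar and C.~Prieto.
\newblock A classification of cohomology transfers for ramified covering maps.
\newblock {\em Fund. Math.}, 189:1--25, 2006.

\bibitem[Aum44]{aumann}
G.~Aumann.
\newblock \"Uber R\"aume mit Mittelbildungen.
\newblock {\em Math. Ann.}, 119:210--215, 1944.

\bibitem[BH15]{blumberg-hill}
A.~J. Blumberg and M.~A. Hill.
\newblock Operadic multiplications in equivariant spectra, norms, and transfers.
\newblock {\em Adv. Math.}, 285:658--708, 2015.

\bibitem[BK72]{bousfield-kan}
A.~K. Bousfield and D.~M. Kan.
\newblock {\em Homotopy limits, completions and localizations}.
\newblock Lecture Notes in Math. 304, Springer-Verlag, 1972.

\bibitem[Bro62]{browder}
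W.~Browder.
\newblock Homotopy commutative $H$-spaces.
\newblock {\em Ann. of Math. (2)}, 75:283--311, 1962.

\bibitem[Dol58]{dold}
A.~Dold.
\newblock Homology of symmetric products and other functors of complexes.
\newblock {\em Ann. of Math. (2)}, 68:54--80, 1958.

\bibitem[DP61]{dold-puppe}
A.~Dold and D.~Puppe.
\newblock Homologie nicht-additiver Funktoren. Anwendungen.
\newblock {\em Ann. Inst. Fourier}, 11:201--312, 1961.

\bibitem[DT58]{dold-thom}
A.~Dold and R.~Thom.
\newblock Quasifaserungen und unendliche symmetrische Produkte.
\newblock {\em Ann. of Math. (2)}, 67:239--281, 1958.

\bibitem[Eck54]{eckmann}
B.~Eckmann.
\newblock R\"aume mit Mittelbildungen.
\newblock {\em Comment. Math. Helv.}, 28:329--340, 1954.

\bibitem[GW18]{gutierrez-white}
J.~J. Guti\'errez and D.~White.
\newblock Encoding equivariant commutativity via operads.
\newblock {\em Algebr. Geom. Topol.}, 18:2919--2962, 2018.

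\bibitem[Hub69]{hubbuck}
J.~R. Hubbuck.
\newblock On homotopy commutative $H$-spaces.
\newblock {\em Topology}, 8:119--126, 1969.

\bibitem[IK85]{iriye-kono}
K.~Iriye and A.~Kono.
\newblock Mod $p$ retracts of $G$-product spaces.
\newblock {\em Math. Z.}, 190:357--363, 1985.

\bibitem[Jam55]{james-reduced}
I.~M. James.
\newblock Reduced product spaces.
\newblock {\em Ann. of Math. (2)}, 62:170--197, 1955.

\bibitem[Jam56]{james-symmetric}
I.~M. James.
\newblock Symmetric functions of several variables whose range and domain is a sphere.
\newblock {\em Bol. Soc. Mat. Mexicana}, 1:85--88, 1956.

\bibitem[Jam57]{james-commutative}
I.~M. James.
\newblock Commutative products on spheres.
\newblock {\em Proc. Cambridge Philos. Soc.}, 53:63--68, 1957.

\bibitem[KP72]{kahn-priddy}
D.~S. Kahn and S.~B. Priddy.
\newblock Applications of the transfer to stable homotopy theory.
\newblock {\em Bull. Amer. Math. Soc.}, 78:981--987, 1972.

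\bibitem[Kuh82]{kuhn}
N.~J. Kuhn.
\newblock A Kahn--Priddy sequence and a conjecture of G.~W.~Whitehead.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 92:467--483, 1982.

\bibitem[KP85]{kuhn-priddy}
N.~J. Kuhn and S.~B. Priddy.
\newblock The transfer and Whitehead's conjecture.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 98:459--480, 1985.

\bibitem[LW91]{lin-williams}
J.~P. Lin and F.~Williams.
\newblock Homotopy-commutative $H$-spaces.
\newblock {\em Proc. Amer. Math. Soc.}, 113:857--865, 1991.

\bibitem[May72]{may}
J.~P. May.
\newblock {\em The geometry of iterated loop spaces}.
\newblock Lecture Notes in Math. 271, Springer-Verlag, 1972.

\bibitem[Mil82]{miller}
H.~Miller.
\newblock An algebraic analogue of a conjecture of G.~W.~Whitehead.
\newblock {\em Proc. Amer. Math. Soc.}, 84:131--137, 1982.

\bibitem[Ser53]{serre}
J.-P. Serre.
\newblock Groupes d'homotopie et classes de groupes ab\'eliens.
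\newblock {\em Ann. of Math. (2)}, 58:258--294, 1953.

\bibitem[Spa59]{spanier}
E.~Spanier.
\newblock Infinite symmetric products, function spaces, and duality.
\newblock {\em Ann. of Math. (2)}, 69:142--198, 1959.

\bibitem[Wei04]{weinberger}
S.~Weinberger.
\newblock On the topological social choice model.
\newblock {\em J. Econom. Theory}, 115:377--384, 2004.

\end{thebibliography}

\end{document}
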